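# Largest and typical dimensions for symmetric groups: the exact constant and Vershik's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the largest dimension of an irreducible representation of $S_n$ is $\sqrt{n!}\,\exp(-\mathfrak d\sqrt n+O(n^{1/4}\log n))$, where $\mathfrak d=0.70034\ldots$ is given by an explicit series. We also prove Vershik's conjecture that, for every $\beta>0$, the normalized log-dimension of a diagram chosen with probability proportional to $(\dim\lambda)^\beta$ converges to a constant. Deviations have probability at most $e^{-c\sqrt n}$. The case $\beta=2$ settles the pointwise Vershik–Kerov entropy conjecture.

## 1. Introduction

For a partition $\lambda\vdash n$ and $\beta>0$, put
$$X(\lambda)=\log\frac{\sqrt{n!}}{\dim\lambda},\qquad \mathbb P_{n,\beta}(\lambda)=\frac{(\dim\lambda)^\beta}{\sum_{\lambda'\vdash n}(\dim\lambda')^\beta}.$$
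The Plancherel measure is $\mathbb P_{n,2}=e^{-2X}$.

### Previous results

Vershik and Kerov [VK] showed that both the minimum of $X/\sqrt n$ and its Plancherel-typical value stay between positive constants. Three problems followed.

1. **The largest dimension.** Aggarwal and Elboim [AE] proved that $\min X=\mathfrak d\sqrt n+O(\sqrt n/\log n)$ for some constant $\mathfrak d$. They write that they have no explicit formula for it, nor "any reason to suspect that one should exist".

2. **The entropy conjecture.** Bufetov [B] proved that $2X/\sqrt n$ converges to a constant $H$ in Plancherel probability. Vershik and Kerov conjectured convergence along almost every infinite Young tableau. This is stated as open in [B], [VP] and [V2, §6.4].

3. **General $\beta$.** Vershik [V1] predicted that $X/\sqrt n$ converges to a constant under $\mathbb P_{n,\beta}$ for every $\beta>0$. Bufetov's method needs the determinantal structure at $\beta=2$, and [AE] leaves the other finite $\beta$ open. Han and Xiong [HX] conjecture that the expected number of distinct parts is asymptotic to $c(\beta)\sqrt n$, with $c(\beta)$ nondecreasing.

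### New results

Encode $\lambda$ by $\omega\in\{0,1\}^{\mathbb Z}$, where $\omega_x=1$ exactly when $x=\lambda_i-i$ for some $i\ge1$. Let $\tau$ be the shift. A function of $\omega$ is *local* if it depends on finitely many coordinates. The density of the limit shape is $\rho(u)=\frac1\pi\arccos\frac u2$ on $[-2,2]$, extended by $1$ on the left and $0$ on the right.

**Theorem 1.** *We have*
$$\max_{\lambda\vdash n}\dim\lambda=\sqrt{n!}\,\exp\big(-\mathfrak d\sqrt n+O(n^{1/4}\log n)\big),$$
*where*
$$\mathfrak d=\frac{4\log\pi}{\pi^2}+\sum_{m=2}^\infty\Big(\frac{4m^2}{\pi^2}-\frac{2m}{\pi}\cot\frac{\pi}{2m}\Big)\log\frac{m^2}{m^2-1}=0.70034\ldots$$
*An explicit rounding of the limit shape attains this asymptotic.*

*Moreover, let $\lambda$ be any maximizer and let $m\ge2$. For all but $O(m^2n^{1/4}\log n)$ integers $x$,*
$$\omega_x+\dots+\omega_{x+m-1}-\Big\lfloor\int_x^{x+m}\rho(t/\sqrt n)\,dt\Big\rfloor\in\{0,1\}.$$

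**Theorem 2.** *The limit*
$$P(\beta)=\lim_{n\to\infty}\frac1{\sqrt n}\log\sum_{\lambda\vdash n}\Big(\frac{\dim\lambda}{\sqrt{n!}}\Big)^\beta$$
*exists and is continuously differentiable on $(0,\infty)$. Put $\kappa=-P'$. For every $\beta,\varepsilon>0$ there is $c>0$ such that, for large $n$,*
$$\mathbb P_{n,\beta}\big(|X/\sqrt n-\kappa(\beta)|>\varepsilon\big)\le e^{-c\sqrt n}.$$

*Furthermore, for each $\beta$ there are shift-invariant probability measures $\mu_{\beta,\theta}$, defined for almost every $\theta\in[0,1]$, with the following property. For every local $g$ and continuous $\chi$,*
$$\frac1{\sqrt n}\sum_{|x|\le2\sqrt n}\chi(x/\sqrt n)\,g(\tau^x\omega)\longrightarrow\int_{-2}^2\chi(u)\,\mu_{\beta,\rho(u)}(g)\,du,$$
*with a probability bound of the same form.*

**Corollary 3.**

*(a) For Plancherel-almost every infinite tableau $(\lambda^{(n)})$, we have $-n^{-1/2}\log\mathbb P_{n,2}(\lambda^{(n)})\to H$.*

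*(b) For every $\beta>0$, the number of distinct parts divided by $\sqrt n$ converges to a constant under $\mathbb P_{n,\beta}$, in probability and in mean.*

*(c) For every $t>\mathfrak d$,*
$$\lim_{n\to\infty}\frac1{\sqrt n}\log\#\{\lambda\vdash n:\dim\lambda\ge\sqrt{n!}\,e^{-t\sqrt n}\}=\inf_{\beta>0}\,(\beta t+P(\beta)).$$

Part (b) is the existence part of the Han–Xiong conjecture. We do not prove its monotonicity part, and we do not claim that the error in Theorem 1 is optimal.

### Method

We rewrite the hook formula as a quadratic energy, with nonnegative couplings, of an integer height function. This is a lattice version of the variational formula of [VK]. Rounding the limit shape essentially minimizes the contributions of all distances at once. This is the mechanism behind the "most homogeneous" ground states of Hubbard [Hu] and Pokrovsky–Uimin [PU].

For Theorem 2, the limit $P$ is obtained by cutting and gluing, in the spirit of [AE] and [LS]. The main difficulty is to exclude coexisting phases at every $\beta$. The model for this is Sheffield's theory of convex gradient models [S], but our argument is different. We average two phases of slightly different densities, and a discrete Prékopa–Leindler inequality shows that coexistence forces a large second difference of the pressure. This can happen only on a null set of densities.

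We use standard facts about entropy rates [W, Ch. 8] and the following theorem.

**Discrete Prékopa–Leindler inequality** (Klartag–Lehec [KL]; see also [HKS]). *Let $F_1,\dots,F_4:\mathbb Z^\ell\to[0,\infty)$ satisfy*
$$F_1(x)F_2(y)\le F_3\big(\lfloor\tfrac{x+y}2\rfloor\big)\,F_4\big(\lceil\tfrac{x+y}2\rceil\big)\quad\text{for all }x,y,$$
*where rounding is coordinatewise. Then $(\sum F_1)(\sum F_2)\le(\sum F_3)(\sum F_4)$.*

Throughout, $n$ is large and $R=\sqrt n$. Unless indicated otherwise, $C$ and $c$ denote positive absolute constants.

## 2. The hook formula as an energy

Put $\phi(x)=\sum_{y\ge x}\omega_y$ and $x_-=\max(-x,0)$. Then $\phi(x)-x_-$ counts the boxes of content $x$. Thus partitions correspond to integer functions $\phi$ that satisfy $\phi(x)-\phi(x+1)\in\{0,1\}$ and equal $x_-$ for large $|x|$. Inclusion of diagrams is the pointwise order. Boxes of hook length $j$ correspond to the $x$ with $\omega_x=0$ and $\omega_{x+j}=1$.

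Let $\xi=2R\cos\Theta$, with $\Theta$ uniform on $[0,\pi]$. The limit shape is
$$\bar\phi(x)=\mathbb E(\xi-x)_+=\int_x^\infty\rho(t/R)\,dt.$$
It equals $x_-$ for $|x|\ge2R$.

Write $\Delta\psi(x)=\psi(x+1)-2\psi(x)+\psi(x-1)$. Then $\nu(x):=\Delta\bar\phi(x)=\mathbb E(1-|\xi-x|)_+$ is the law of the unbiased random rounding $\hat\xi$ of $\xi$ to an adjacent integer. Summation by parts gives
$$\sum_x(\bar\phi(x)-x_-)=\tfrac12\mathbb E\hat\xi^2\in[n,n+\tfrac18].\tag{1}$$

For $\lambda\vdash n$, set $f=\phi-\bar\phi$ on $\mathbb Z$. It is supported in $[-2n,2n]$, and $|\sum f|\le1/8$. Define
$$a_1=0,\qquad a_m=\log\frac{m^2}{m^2-1}\quad(m\ge2),\qquad \mathcal E(f)=\frac12\sum_{x<y}a_{y-x}(f(x)-f(y))^2.$$
We have $m^{-2}\le a_m\le2m^{-2}$ for $m\ge2$, and $\sum a_m=\log2$. Finally, let
$$c_0=\frac{4\log\pi}{\pi^2},\qquad w(x)=\operatorname{arccosh}\max\Big(1,\frac{|x|}{2R}\Big).$$
Since $f\ge0$ wherever $w>0$, we have $\langle f,w\rangle\ge0$.

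**Proposition 4.** *There is a function $\zeta$, depending only on $n$, such that $\sum_x|\zeta(x)|\le C$ and, uniformly in $\lambda\vdash n$,*
$$X(\lambda)=c_0R+\mathcal E(f)+\langle f,w\rangle+\langle f,\zeta\rangle+O(\log n).$$

*Proof.* Let $L(k)=\log|k|$ for $k\ne0$, and let $L(0)=-\log2$. The function
$$G(k)=\sum_{j\ge1}(|k|-j)_+\log j-\frac{|k|}2\log2$$
satisfies $\Delta G=L$. Put $Q(\psi)=\frac12\sum_{x,y}G(x-y)\Delta\psi(x)\Delta\psi(y)$.

We have $\omega_x=\sum_{z>x}\Delta\phi(z)$ and $1-\omega_x=\sum_{z\le x}\Delta\phi(z)$. Hence, for $j\ge0$,
$$\sum_x(1-\omega_x)\omega_{x+j}=\frac12\sum_{z,z'}(|z-z'|-j)_+\,\Delta\phi(z)\Delta\phi(z').$$
The left side vanishes for $j=0$. So $Q(\phi)$ is the logarithm of the hook product, and the hook formula gives $X=Q(\phi)-\frac12\log n!$.

Next, $\Delta L(\pm m)=-a_m$ for $m\ge1$, and $\Delta L(0)=2\sum a_m$. Summation by parts therefore gives
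$$Q(\phi)=Q(\bar\phi)+\langle f,L*\nu\rangle+\mathcal E(f).$$

*The linear term.* Extend $L$ piecewise linearly to $\mathbb R$. Then $(L*\nu)(x)=\mathbb EL(x-\xi)$. The potential of the arcsine law is $\mathbb E\log|x-\xi|=\log R+w(x)$. Thus $L*\nu=\log R+w+\zeta$, where
$$\zeta(x)=\mathbb E\big[L(x-\xi)-\log|x-\xi|\big].$$
Since $L(t)-\log|t|=O(t^{-2})$ for $|t|\ge1$,
$$\sum_x|\zeta(x)|\le C+\mathbb E\log\frac1{\operatorname{dist}(\xi,\mathbb Z)}\le C.$$
The last step is Hölder's inequality: $\xi/R$ has a fixed density in $L^{3/2}$, and $u\mapsto\log\operatorname{dist}(Ru,\mathbb Z)$ is bounded in $L^3[-2,2]$. The constant $\log R$ contributes $O(\log n)$, because $|\sum f|\le1/8$.

*The constant term.* For $k\ge1$ we have $G(k)=\sum_{i<k}\log i!-\frac k2\log2$. Summing Stirling's formula gives $G(k)=F(k)+O(\log(2+|k|))$, where
$$F(t)=\tfrac12t^2\log|t|-\tfrac34t^2+\tfrac12|t|\log\pi.$$
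Let primes on $\xi,\hat\xi$ denote independent copies. The rounding is unbiased, and the measure $|F''|$ has mass $O(\log n)$ on each interval of length $4$ in $[-5R,5R]$. Therefore
$$Q(\bar\phi)=\tfrac12\mathbb EG(\hat\xi-\hat\xi')=\tfrac12\mathbb EF(T)+O(\log n),\qquad T=\xi-\xi'.$$
By the sum-to-product formula, $T$ has the law of $\xi\xi'/R$. For $Z=2\cos\Theta$ we have $\mathbb EZ^2=2$, $\mathbb E|Z|=4/\pi$ and $\mathbb EZ^2\log|Z|=1$. Consequently
$$\mathbb ET^2=4n,\qquad\mathbb E|T|=16R/\pi^2,\qquad\mathbb ET^2\log|T|=4n\log R+4n.$$
So $Q(\bar\phi)=\frac12(n\log n-n)+c_0R+O(\log n)$. Stirling's formula finishes the proof. ∎

We now use integrality. For $x<y$, write
$$b=b(x,y)=\{\bar\phi(x)-\bar\phi(y)\},\qquad j=j(x,y)=\phi(x)-\phi(y)-\lfloor\bar\phi(x)-\bar\phi(y)\rfloor,$$
where braces denote the fractional part. Then $f(x)-f(y)=j-b$, and
$$(j-b)^2=b(1-b)+(1-2b)(j-b)+j(j-1).\tag{2}$$
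Since $j$ is an integer,
$$0\le j(j-1)\le2(j-b)^2,\qquad|j-b|\le1+\sqrt{j(j-1)}.\tag{3}$$
Define the *defect* $\mathcal D=\frac12\sum_{x<y}a_{y-x}\,j(j-1)$. By (3), $0\le\mathcal D\le2\mathcal E(f)$.

**Lemma 5.** *Suppose that $\sum_x|\gamma(x)|\le A_1$, and that $|\sum_{x\in I}\gamma(x)|\le A_2$ for every interval $I$. Then*
$$|\langle f,\gamma\rangle|\le CA_1\log n+C\sqrt{A_1A_2\,\mathcal D\log n}.$$

*Proof.* Take an integer interval $I_0\supset[-2n,2n]$ whose cardinality is a power of two and at most $10n$. Subdivide it dyadically. Let $I^-,I^+$ be the halves of $I$, let $f_I$ be the mean of $f$ on $I$, and let $\gamma(I)=\sum_I\gamma$. The Haar expansion reads
$$\langle f,\gamma\rangle=f_{I_0}\gamma(I_0)+\frac12\sum_I(f_{I^-}-f_{I^+})\,\gamma_I,\qquad\gamma_I=\gamma(I^-)-\gamma(I^+).$$
The first term is at most $A_1$ in absolute value.

Let $\mathcal D_I$ be the contribution of $I^-\times I^+$ to $\mathcal D$, so that $\sum_I\mathcal D_I\le\mathcal D$. Use (3) for pairs with $y-x\ge2$, and use $|f(x)-f(x+1)|\le1$ for the adjacent pair. This gives $|f_{I^-}-f_{I^+}|\le1+\sqrt{8\mathcal D_I}$.

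Finally, $\sum_I|\gamma_I|\le CA_1\log n$ and $|\gamma_I|\le2A_2$. The Cauchy–Schwarz inequality gives the result. ∎

Apply the lemma to $\zeta$ and to point masses. With $Y=X-c_0R$ and $\mathcal E=\mathcal E(f)$, we obtain
$$\big|Y-\mathcal E-\langle f,w\rangle\big|+\max|f|\le C\big(\log n+\sqrt{\mathcal E\log n}\big).\tag{4}$$

## 3. Proof of Theorem 1

**The main term.** Let $B(t)=\{t\}(1-\{t\})$ and $I_m=\int_{-2}^2B(m\rho(u))\,du\le1$. On $(0,1)$, the second derivative of $s\mapsto B(ms)$ is $-2m^2+2m\sum_{i=1}^{m-1}\delta_{i/m}$. Substituting $u=2\cos\pi s$ and integrating by parts twice gives
$$I_m=2\pi\int_0^1B(ms)\sin\pi s\,ds=\frac{8m^2}{\pi^2}-\frac{4m}\pi\cot\frac\pi{2m}.$$
Thus the constant in Theorem 1 is $\mathfrak d=c_0+\frac12\sum_ma_mI_m$.

For $t\in[x,x+1]$, both $\bar\phi(x)-\bar\phi(x+m)$ and $m\rho(t/R)$ lie in the interval $[m\rho((x+m)/R),\,m\rho(x/R)]$. The lengths of these intervals sum to $m^2$, and $B$ is $1$-Lipschitz. Hence
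$$\sum_xB\big(\bar\phi(x)-\bar\phi(x+m)\big)=RI_m+O(m^2).$$

Let $M=\lfloor\sqrt R/\log n\rfloor$. Subscripts $\le M$ and $>M$ restrict sums according to the distance $y-x$. Summing (2) over distances at most $M$ gives
$$\mathcal E=(\mathfrak d-c_0)R+\langle f,\gamma\rangle+\mathcal D_{\le M}+\mathcal E_{>M}+O(M+R/M),\tag{5}$$
where
$$\gamma(x)=\sum_{m\le M}a_m\big(b(x-m,x)-b(x,x+m)\big).$$

The function $x\mapsto\bar\phi(x)-\bar\phi(x+m)$ decreases from $m$ to $0$, so its fractional part has total variation at most $2m$. The bracket in $\gamma$ therefore has $\ell^1$ norm at most $2m^2$. Its sum over any interval telescopes and is at most $m$ in absolute value. So Lemma 5 applies to $\gamma+\zeta$ with $A_1=CM$ and $A_2=C\log n$:
$$|\langle f,\gamma+\zeta\rangle|\le CM\log n+C\sqrt{M\mathcal D}\,\log n\le\tfrac14\mathcal D+CM\log^2n.\tag{6}$$

**Lower bound on $X$.** By (3), $\mathcal E_{>M}\ge\frac12\mathcal D_{>M}$. Proposition 4, (5) and (6) now give, for every $\lambda\vdash n$,
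$$X(\lambda)\ge\mathfrak dR+\tfrac14\mathcal D-C\sqrt R\log n.\tag{7}$$

**Construction.** Let $k=n-\sum_x(\lfloor\bar\phi(x)\rfloor-x_-)$. By (1), the integer $k$ lies between $0$ and the number of $x$ with $\bar\phi(x)\notin\mathbb Z$. Round $\bar\phi$ up at the $k$ sites with the largest fractional parts, taking leftmost sites first in case of ties. Round it down elsewhere. Call the result $\phi$.

This rule gives $-1<f(x)-f(y)\le1$ for all $x<y$. Hence $j(x,y)\in\{0,1\}$ for every pair. In particular $\phi(x)-\phi(x+1)\in\{0,1\}$ whenever $\bar\phi(x)-\bar\phi(x+1)<1$. In the remaining case $x+1\le-2R$, and $\phi=\bar\phi$ at both sites.

So $\phi$ is a partition of $n$, with $\mathcal D=0$ and $\langle f,w\rangle=0$. Since $|f|\le1$ and $f$ is supported in $[-2R,2R]$, we have $\mathcal E_{>M}\le CR/M$. Proposition 4, (5) and (6) give $X\le\mathfrak dR+C\sqrt R\log n$.

Together with (7), this proves the asymptotic formula. It also shows that every maximizer has $\mathcal D\le C\sqrt R\log n$. Each $x$ with $j(x,x+m)\notin\{0,1\}$ contributes at least $m^{-2}$ to $\mathcal D$, which proves the last assertion. ∎

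## 4. The model at fixed density

Fix $\beta>0$ and $\theta\in[0,1]$. Identify a word $(\omega_0,\dots,\omega_{\ell-1})$ with its height function $h(x)=\omega_0+\dots+\omega_{x-1}$, for $0\le x\le\ell$. Put $\tilde h(x)=h(x)-\theta x$ and
$$E_\theta(h)=\frac12\sum_{0\le x<y\le\ell}a_{y-x}\big(\tilde h(y)-\tilde h(x)\big)^2.$$
For a local function $g$, let
$$Z_\ell(\beta,\theta;g)=\sum_h\exp\Big(-\beta E_\theta(h)+\sum_xg(\tau^x\omega)\Big),$$
where the inner sum runs over the translates of $g$ determined by the word.

The shift-invariant probability measures $\mu$ on $\{0,1\}^{\mathbb Z}$ form a compact set. The entropy rate $s(\mu)$ is upper semicontinuous on this set. Define
$$V(m)=\mathbb E_\mu\tilde h(m)^2,\qquad e_\theta(\mu)=\frac12\sum_ma_mV(m)\in[0,\infty].$$
The function $e_\theta(\mu)$ is jointly lower semicontinuous in $(\theta,\mu)$.

**Lemma 6.** *The limit $p(\beta,\theta;g)=\lim_\ell\ell^{-1}\log Z_\ell(\beta,\theta;g)$ exists and equals*
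$$\max_\mu\,[s(\mu)-\beta e_\theta(\mu)+\mu(g)].$$

*Proof.* The marginal of $\mu$ on $\ell$ sites has entropy at least $\ell s(\mu)$ and mean energy at most $\ell e_\theta(\mu)$. The finite Gibbs variational inequality gives the lower bound for the $\liminf$.

Conversely, concatenate independent words drawn from the Gibbs distribution defining $Z_\ell$, and apply a uniform random shift. The resulting stationary measure has entropy rate $1/\ell$ times the entropy of that distribution. Its energy from distances at most $M$, and its mean of $g$, differ from the corresponding per-site Gibbs averages by $O_{M,g}(1/\ell)$. Take a limit point along a subsequence realizing the $\limsup$. Use upper semicontinuity of $s$, and then let $M\to\infty$. ∎

Write $p(\beta,\theta)=p(\beta,\theta;0)$, and call the maximizers for $g=0$ *equilibria*. By Lemma 6, $p$ is upper semicontinuous in $\theta$. Counting words, and testing with $h(x)=\lfloor\theta x\rfloor$, gives $-\beta\le p\le\log2$. In particular, equilibria have finite energy.

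**Lemma 7.** *Let $\mu$ be an equilibrium.*

*(i) We have $\sum_{m\le\ell}V(m)/m=o(\ell)$ and $V(\ell)=o(\ell)$.*

*(ii) If $W_\ell$ are sets of words of length $\ell$ with $\mu(W_\ell)\ge1/3$, then*
$$\sum_{h\in W_\ell}e^{-\beta E_\theta(h)}\ge e^{\ell p(\beta,\theta)-o(\ell)}.$$

*(iii) If $\mu$ is the only equilibrium, then*
$$\partial_\beta p(\beta,\theta)=-e_\theta(\mu),\qquad \partial_tp(\beta,\theta;tg)|_{t=0}=\mu(g).$$

*Proof.* (i) Since $\sum V(m)/m^2<\infty$, the first claim is Kronecker's lemma. Averaging $V(\ell)\le2V(m)+2V(\ell-m)$ over $0\le m\le\ell$ gives $V(\ell)\le4\sum_{1\le m\le\ell}V(m)/m$.

(ii) Let $Q_\ell=e^{-\beta E_\theta}/Z_\ell$. The relative entropy of the marginal of $\mu$ with respect to $Q_\ell$ is at most $\log Z_\ell-\ell p=o(\ell)$. It is also at least $\mu(W_\ell)\log(1/Q_\ell(W_\ell))-\log2$. Hence $Q_\ell(W_\ell)\ge e^{-o(\ell)}$.

(iii) Let $(\beta_k,t_k)\to(\beta,0)$, and let $\mu_k$ be a maximizer for $(\beta_k,\theta;t_kg)$. The energies $e_\theta(\mu_k)$ are bounded, so comparison with $\mu$ gives $s(\mu_k)-\beta e_\theta(\mu_k)\to p(\beta,\theta)$. Semicontinuity and uniqueness give $\mu_k\to\mu$, and then $e_\theta(\mu_k)\to e_\theta(\mu)$.

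The increment $p(\beta_k,\theta;t_kg)-p(\beta,\theta)$ lies between the values of
$$\mu'\mapsto-(\beta_k-\beta)e_\theta(\mu')+t_k\mu'(g)$$
at $\mu$ and at $\mu_k$. This proves both formulas. ∎

The last comparison also bounds these difference quotients uniformly in $\theta$.

## 5. Uniqueness of the equilibrium

**Proposition 8.** *For every $\beta>0$, the equilibrium is unique for Lebesgue-almost every $\theta\in[0,1]$.*

*Proof.* Write $p(\theta)=p(\beta,\theta)$. In Steps 1–3, the terms $O(1)$ are bounded as $\ell\to\infty$ with the other parameters fixed, uniformly in the words.

**Step 1: averaging two words.** Let $\varepsilon>0$ be small, and let $\theta_\pm=\theta\pm\varepsilon\in[0,1]$. Take words $h_\pm$ of length $\ell$ with
$$|h_\pm(\ell)-\theta_\pm\ell|\le\varepsilon\ell/2.\tag{8}$$
Their difference $q=h_+-h_-$ is $1$-Lipschitz, with $q(0)=0$ and $\varepsilon\ell\le q(\ell)\le3\varepsilon\ell$.

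The functions $k_-=\lfloor(h_++h_-)/2\rfloor$ and $k_+=\lceil(h_++h_-)/2\rceil$ are again height functions of words. Their sum is $h_++h_-$, and their difference is the parity of $q$. Write $m=y-x$ and $z=q(y)-q(x)$. The parallelogram identity gives
$$\begin{aligned}\mathcal G&:=E_{\theta_+}(h_+)+E_{\theta_-}(h_-)-E_\theta(k_+)-E_\theta(k_-)\\&=\frac14\sum_{x<y}a_m\big[(z-2\varepsilon m)^2-\mathbf 1_{z\text{ odd}}\big].\end{aligned}$$

For $m>1/\varepsilon$, bound the bracket below by $-1$. These pairs contribute at least $-C\varepsilon\ell$.

For $m\le1/\varepsilon$, bound the bracket below by $(z-1)_+-4\varepsilon mz$. At fixed $m$, the sum of $z$ over $x$ is $mq(\ell)+O(m^2)$. Since $a_mm^2\le2$, we get
$$\mathcal G\ge\tfrac14J-C\varepsilon\ell-O(1),\qquad J=\sum_{0<y-x\le1/\varepsilon}a_{y-x}\big(q(y)-q(x)-1\big)_+.\tag{9}$$

**Step 2: frequent disagreement makes $J$ large.** Fix $\delta\in(0,1]$, $\eta\in(0,10^{-3})$ and an integer $r\ge2/\delta$. Let $r$ divide $\ell$, and consider the blocks $K_i=\{ir,\dots,ir+r-1\}$. Call a block *active* if the two words differ in at least $\delta r$ of its positions. Let $\iota_i$ be $0$ for active blocks and $1$ otherwise.

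Suppose that at most $4\eta\ell/r$ blocks are inactive. We claim that, for $\varepsilon$ small in terms of $r$ and $\eta$,
$$J\ge c\,\delta^2\log(1/\eta)\,\varepsilon\ell-O(1).\tag{10}$$

First we choose an integer $\Lambda_i$ such that each of the inequalities
$$q\le\Lambda_i,\qquad q\ge\Lambda_i+1-\iota_i$$
holds on at least $\delta r/8$ sites of $K_i$. Let $v$ be an integer median of $q$ on $K_i$. If the block is inactive, take $\Lambda_i=v$.

If the block is active, $q$ changes along at least $\delta r-1\ge\delta r/2$ edges inside it. Thus $q\ne v$ on at least $\delta r/4$ of its sites. Take $\Lambda_i=v$ if at least half of these sites have $q>v$, and take $\Lambda_i=v-1$ otherwise.

It follows that, for $j\ge2$,
$$\sum_{x\in K_i,\ y\in K_{i+j}}\big(q(y)-q(x)-1\big)_+\ge\Big(\frac{\delta r}8\Big)^2\big(\Lambda_{i+j}-\Lambda_i-\iota_{i+j}\big).$$
Sum over $i$. The labels telescope to $jq(\ell)+O(j^2r)$, so
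$$\sum_i\big(\Lambda_{i+j}-\Lambda_i-\iota_{i+j}\big)\ge j\varepsilon\ell-4\eta\ell/r-O(j^2r).$$

Now restrict to $8\eta/(\varepsilon r)\le j\le1/(2\varepsilon r)$, which forces $j\ge2$ when $\varepsilon$ is small. The last expression is then at least $j\varepsilon\ell/2-O(1)$. The pairs involved satisfy $2\le y-x\le2jr\le1/\varepsilon$, so $a_{y-x}\ge(2jr)^{-2}$. Therefore
$$J\ge\frac{\delta^2\varepsilon\ell}{512}\sum_j\frac1j-O(1).$$
As $\varepsilon\to0$, the harmonic sum tends to $\log(1/(16\eta))$, which exceeds $\frac12\log(1/\eta)$. This proves (10).

**Step 3: a second-difference inequality.** Let $A_+,A_-\subset\{0,1\}^r$ be at Hamming distance at least $\delta r$. Let $S$ be the set of densities at which there are equilibria $\mu_+,\mu_-$ with $\mu_\pm(A_\pm)\ge1-\eta$.

The set $S$ is Borel. Indeed, the maxima of $s-\beta e_\theta$ over the compact sets $\{\mu:\mu(A_\pm)\ge1-\eta\}$ are upper semicontinuous in $\theta$, and $S$ is the set where both equal $p$.

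Suppose that $\theta_+,\theta_-\in S$. Let $W_\pm$ consist of the words that satisfy (8) and have at most $2\eta\ell/r$ blocks outside $A_\pm$. By Markov's inequality and Lemma 7(i), the appropriate equilibrium at $\theta_\pm$ gives $W_\pm$ probability at least $1/2-o(1)$. So Lemma 7(ii) applies to $W_\pm$.

Every pair in $W_+\times W_-$ satisfies (9) and (10). Let $\mathcal G_{\min}$ be the minimum of $\mathcal G$ over these pairs. Regard height functions as points of $\mathbb Z^\ell$, and apply the discrete Prékopa–Leindler inequality to
$$F_1=\mathbf 1_{W_+}e^{-\beta E_{\theta_+}},\qquad F_2=\mathbf 1_{W_-}e^{-\beta E_{\theta_-}},\qquad F_3=F_4=e^{-\beta E_\theta-\beta\mathcal G_{\min}/2},$$
each extended by zero. Take logarithms, divide by $\ell$, and let $\ell\to\infty$.

If $\theta_+$ and $\theta_-$ are not both in $S$, do the same using only (8), (9) and $J\ge0$. In both cases,
$$2p(\theta)-p(\theta+\varepsilon)-p(\theta-\varepsilon)\ge\beta\varepsilon\Big[c\,\delta^2\log(1/\eta)\,\mathbf 1_S(\theta+\varepsilon)\mathbf 1_S(\theta-\varepsilon)-C\Big].\tag{11}$$

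**Step 4: integration.** Integrate (11) against a smooth function $\chi$, compactly supported in $(0,1)$, with $0\le\chi\le1$. Since $p$ is bounded, moving the second difference onto $\chi$ shows that the left side is $O(\varepsilon^2)$.

Divide by $\varepsilon$ and let $\varepsilon\to0$. Translation is continuous in $L^1$, so $c\,\delta^2\log(1/\eta)\int_S\chi\le C$. Hence
$$|S|\le\frac C{\delta^2\log(1/\eta)},\tag{12}$$
uniformly in $r$ and $A_\pm$.

**Step 5: conclusion.** Both $s$ and $e_\theta$ are the integrals of their values on ergodic components. So if the equilibrium at $\theta$ is not unique, there are two distinct ergodic equilibria $\mu_\pm$. After relabelling them, there are a finite word $v$ and rationals $\alpha_\pm$ with
$$\mu_-(v)<\alpha_-<\alpha_+<\mu_+(v).$$

Let $A_+$ be the words of length $r$ with at least $\alpha_+r$ occurrences of $v$, and let $A_-$ be those with at most $\alpha_-r$. Their Hamming distance is at least $\delta r$, where $\delta=(\alpha_+-\alpha_-)/|v|$ does not depend on $r$.

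By the ergodic theorem, for each $\eta$ the density $\theta$ belongs to the corresponding set $S$ for all large $r$. Fatou's lemma and (12), followed by $\eta\to0$, show that the densities associated with a given triple $(v,\alpha_-,\alpha_+)$ form a null set. There are countably many triples. ∎

We write $\mu_{\beta,\theta}$ for the equilibrium when it is unique.

## 6. From words to Young diagrams

Recall that $Y=X-c_0R$. For local $g$ and continuous $\chi$, put
$$G_n=\sum_{|x|\le2R}\chi(x/R)\,g(\tau^x\omega).$$

**Proposition 9.** *For every $\beta>0$,*
$$\limsup_{n\to\infty}\frac1R\log\sum_{\lambda\vdash n}e^{-\beta Y+G_n}\le\int_{-2}^2p\big(\beta,\rho(u);\chi(u)g\big)\,du.$$
*For $g=0$, the limit exists and equality holds.*

*Proof of the upper bound.* There are at most $e^{3R}$ partitions of $n$, and $G_n=O(R)$. For a large constant $K$, we may therefore discard the diagrams with $Y>KR$. For the others, (4) gives
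$$\mathcal E=O(R),\qquad Y\ge\mathcal E-o(R),\qquad\max|f|=O(\sqrt{R\log n}).\tag{13}$$

The number of ones at positions $x\ge\lceil2R\rceil$ is $f(\lceil2R\rceil)$. The number of zeros at positions $x<-\lceil2R\rceil$ is $f(-\lceil2R\rceil)$. All these positions lie in $[-n,n]$. By (13), there are only $e^{o(R)}$ possibilities for $\omega$ outside $[-2R,2R]$.

Cut $[-2R,2R]$ into blocks $[x_0,x_0+\ell]$ of fixed length, with a bounded remainder. Uniformly within blocks,
$$\bar\phi(x)-\bar\phi(y)=(y-x)\rho(x_0/R)+o(1).$$
Drop from $\mathcal E$ the pairs not contained in one block. This shows that $\mathcal E$ is at least the sum of the block energies $E_{\rho(x_0/R)}$, up to $o(R)$. Summing independently over the words in the blocks bounds the $\limsup$ by
$$\int_{-2}^2\frac1\ell\log Z_\ell\big(\beta,\rho(u);\chi(u)g\big)\,du+O_{g,\chi}(1/\ell).$$
Let $\ell\to\infty$ and use bounded convergence.

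*Proof of the lower bound for $g=0$.* Fix a small $\eta>0$, and let $U=\{u:\eta\le|u|\le2-\eta\}$.

**Choice of words.** For a word of length $\ell$, put
$$\Gamma_\theta(h)=\tilde h(\ell)^2+\sum_{x=1}^\ell\frac{\tilde h(x)^2+(\tilde h(\ell)-\tilde h(\ell-x))^2}{x}.$$
By Lemma 7(i), its mean under an equilibrium is $o(\ell)$. By Lemma 7(ii), for each $u\in U$ and all large $\ell$ there is a set $W$ of words of length $\ell$ with
$$\max_W\Gamma_{\rho(u)}<\eta^2\ell,\qquad\frac1\ell\log\sum_{h\in W}e^{-\beta E_{\rho(u)}(h)}>p(\beta,\rho(u))-\eta.\tag{14}$$
We take $\ell$ so large that $\eta\sqrt\ell\ge1$, that $\log\ell\le\eta\ell$, and that $2/\sqrt\ell<\min(\rho,1-\rho)$ on $U$.

Since $p$ is upper semicontinuous, (14) persists in a neighbourhood of $u$. By compactness, $U$ splits into finitely many intervals, on each of which one pair $(\ell,W)$ works. These choices do not depend on $n$.

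**Gluing.** Dilate each interval by $R$. Fill it, up to a bounded remainder, with blocks of length $\ell$, each followed by a buffer of length $\lceil\eta\ell\rceil$. On each block $[x_0,x_0+\ell]$, choose any $h\in W$ and set
$$\phi(x_0+x)=\lfloor\bar\phi(x_0)\rfloor-h(x).$$
With $\theta=\rho(x_0/R)$, we have $f(x_0+x)=f(x_0)-\tilde h(x)+o(1)$. Thus $D=f(x_0+\ell)-f(x_0)$ satisfies $|D|\le2\eta\sqrt\ell$.

Define a piecewise linear function $\psi$ as follows.

- On each block it goes linearly from $0$ to $D$, and on the following buffer it returns linearly to $0$.
- On $[-\eta R,\eta R]$ it equals $t(1-|x|/(\eta R))$, where $t$ is an integer to be chosen.
- Elsewhere it vanishes.

Off the blocks, put $\phi=\lfloor\bar\phi+\psi\rfloor$. This agrees with the previous definition at both ends of each block.

On buffers, the slope of $\psi$ is at most $2/\sqrt\ell$ in absolute value. So, for bounded $t$ and large $n$, the decrements of $\bar\phi+\psi$ off the blocks lie in $[0,1]$. Hence $\phi$ defines a partition $\lambda_t$, and $\lambda_t\subset\lambda_{t+1}$.

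We have $|\lambda_t|=n+t\eta R+O(R+|t|)$, where the constant depends only on the chosen block lengths. So some bounded $t$ satisfies $|\lambda_t|\le n\le|\lambda_{t+1}|$. Choose $\lambda\vdash n$ between these two diagrams.

Distinct choices of words give distinct $\lambda$. For this $\lambda$, the function $f_1=f-\psi$ satisfies $|f_1|\le1$ off the blocks. Both $f$ and $f_1$ vanish for $|x|\ge2R$.

**Cost of gluing.** Let $d(x)$ be the distance from $x$ to the nearer end of its block, and let $d(x)=0$ off the blocks. Since $a_m\le2m^{-2}$, the pairs not contained in a common block contribute to $\mathcal E(f)$ at most
$$2\mathcal E(\psi)+C\sum_x\frac{f_1(x)^2}{1+d(x)}.\tag{15}$$

The sites off the blocks contribute $O(\eta R)$ to the sum. On a block,
$$\begin{aligned}f_1(x_0+x)&=-\tilde h(x)+\frac x\ell\tilde h(\ell)+O(1)\\&=\big(\tilde h(\ell)-\tilde h(x)\big)-\frac{\ell-x}\ell\tilde h(\ell)+O(1).\end{aligned}$$
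So each block contributes at most $C(\Gamma_\theta(h)+\log\ell)\le C\eta\ell$.

The function $\psi$ is a sum of tents with disjoint supports, so $\mathcal E(\psi)$ is at most twice the sum of their energies. The tent over a block and its buffer has energy at most
$$C\ell D^2\sum_ma_m\min\Big(1,\frac m{\eta\ell}\Big)^2\le\frac{CD^2}\eta\le C\eta\ell.$$
Similarly, the central tent has energy at most $Ct^2=o(R)$. Thus (15) is at most $C\eta R$.

Since $\langle f,w\rangle=0$, estimate (4) gives
$$Y\le\sum_{\text{blocks}}E_{\rho(x_0/R)}(h)+C\eta R+o(R).$$
Sum $e^{-\beta Y}$ over all choices of words. The sum factors over blocks, and its logarithm is bounded below by Riemann sums of the continuous functions in (14). The buffers occupy a proportion $O(\eta)$ of each interval, and $p$ is bounded. Hence
$$\liminf_{n\to\infty}\frac1R\log\sum_{\lambda\vdash n}e^{-\beta Y}\ge\int_{-2}^2p(\beta,\rho(u))\,du-C(1+\beta)\eta.$$
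Let $\eta\to0$. ∎

## 7. Proofs of Theorem 2 and Corollary 3

*Proof of Theorem 2.* Proposition 9 gives
$$P(\beta)=-\beta c_0+\int_{-2}^2p(\beta,\rho(u))\,du.$$

Fix any $\beta>0$. The map $\theta\mapsto2\cos\pi\theta$ sends null sets to null sets. By Proposition 8, the equilibrium at $\rho(u)$ is therefore unique for almost every $u$. Lemma 7(iii) and dominated convergence show that $P$ is differentiable at $\beta$, with
$$\kappa(\beta)=c_0+\int_{-2}^2e_{\rho(u)}(\mu_{\beta,\rho(u)})\,du.\tag{16}$$
Since $P$ is convex and everywhere differentiable, it is $C^1$.

As $t\to0$,
$$\lim_{n\to\infty}\frac1R\log\mathbb E_{n,\beta}\,e^{tX}=P(\beta-t)-P(\beta)=t\kappa(\beta)+o(t).$$
Likewise, Proposition 9 and Lemma 7(iii) give
$$\limsup_{n\to\infty}\frac1R\log\mathbb E_{n,\beta}\,e^{tG_n}\le t\int_{-2}^2\chi(u)\,\mu_{\beta,\rho(u)}(g)\,du+o(t).$$
The exponential Markov inequality, with small $t$ of each sign, gives both probability bounds. ∎

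*Proof of Corollary 3.* (a) The bounds $e^{-c\sqrt n}$ are summable. By the Borel–Cantelli lemma, $X/\sqrt n\to\kappa(\beta)$ almost surely under any coupling of the measures $\mathbb P_{n,\beta}$. Take $\beta=2$ and the Plancherel measure on infinite tableaux. The limit $2\kappa(2)$ must equal Bufetov's constant $H$.

(b) The number of distinct parts is $\sum_x(1-\omega_x)\omega_{x+1}$. With probability tending to one, (13) holds, and then the terms with $|x|>2R$ sum to $o(R)$. Theorem 2 gives convergence in probability. The number of distinct parts is at most $\sqrt{2n}$, so convergence in mean follows.

(c) We first show that $\kappa$ takes every value in $(\mathfrak d,\infty)$. By Theorem 1, the convex function $P(\beta)+\beta\mathfrak d$ takes values in $[0,3]$. Hence $\kappa(\beta)\to\mathfrak d$ as $\beta\to\infty$.

Now fix $\theta\in(0,1)$, and let $s_\theta$ be the entropy of the Bernoulli measure of density $\theta$. Consider the words with $h(ir)=\lfloor\theta ir\rfloor$ for all $i$. They have energy $O_r(\ell)$, and their exponential growth rate tends to $s_\theta$ as $r\to\infty$. So $\liminf_{\beta\to0}p(\beta,\theta)\ge s_\theta$.

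Equilibria have density $\theta$, by Lemma 7(i), and entropy at least $p(\beta,\theta)$. As $\beta\to0$ they therefore converge to the Bernoulli measure, which is the unique entropy maximizer of density $\theta$. That measure has $V(m)=\theta(1-\theta)m$, so its energy is infinite. Lower semicontinuity, Fatou's lemma and (16) give $\kappa(\beta)\to\infty$ as $\beta\to0$. Since $\kappa$ is continuous, it takes every value in $(\mathfrak d,\infty)$.

Let $\Sigma(t)=\inf_\beta(\beta t+P(\beta))$. The upper bound in (c) follows from
$$\#\{\lambda:X\le tR\}\le e^{\beta tR}\sum_\lambda e^{-\beta X}.$$
For the lower bound, take $t'\in(\mathfrak d,t)$ and $\beta$ with $\kappa(\beta)=t'$. For $0<\varepsilon<t-t'$ and large $n$, Theorem 2 gives
$$\#\{\lambda:X\le tR\}\ge\#\{\lambda:|X/R-t'|\le\varepsilon\}\ge\tfrac12e^{\beta(t'-\varepsilon)R}\sum_\lambda e^{-\beta X}.$$
So the lower growth rate is at least $\Sigma(t')$. The function $\Sigma$ is finite and concave on $(\mathfrak d,\infty)$, hence continuous. Let $t'\uparrow t$. ∎
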